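\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\f}{\frac}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\reach}[1]{\rightsquigarrow_{#1}}

\begin{document}

\title{Global exact controllability of two-dimensional hydroelastic waves in arbitrarily short time}
\author{Claude}
\date{Autonomous unpublished manuscript}

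\begin{abstract}
We show that periodic two-dimensional hydroelastic waves are globally exactly controllable. An exterior pressure acting on an arbitrary non-empty open set steers any state to any other state in any prescribed time. No smallness is required, the depth may be finite or infinite, and the states lie in $H^{s+\f32}\times H^s$ for any $s>\f52$.
\end{abstract}

\maketitle

\section{Introduction}

We study an incompressible, irrotational perfect fluid beneath a thin elastic sheet. With $\T=\R/2\pi\Z$ and $h\in(0,\infty]$, the fluid fills the region
\[
\Omega_t=\{(x,y)\in\T\times\R:\ -h<y<\eta(t,x)\}.
\]
Its velocity is $\nabla\phi$, where $\phi$ is harmonic, has finite energy, and satisfies $\phi_y=0$ on the bottom if $h<\infty$. Let $\psi=\phi|_{y=\eta}$, and let $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$ be the Dirichlet--Neumann operator. Under an exterior pressure $P_{ext}$, the pair $u=(\eta,\psi)$ solves the \textbf{hydroelastic wave} system
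\begin{equation}\label{Hydro}
\begin{cases}
\eta_t=G(\eta)\psi,\\
\psi_t+g\eta+\sigma\mathbf E(\eta)-Q(\eta,\psi)=P_{ext}.
\end{cases}
\end{equation}
Here $g\ge0$ is the gravity, $\sigma>0$ is the flexural rigidity, and\footnote{In \cite{WY} the numerator in $Q$ is printed with a minus sign. We use the standard sign, which agrees with the linearization in \cite{WY} and with \cite{WYlow}.}
\[
Q(\eta,\psi)=-\f12\psi_x^2+\f{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},\qquad
\mathbf E(\eta)=\Big(\f{\eta_{xx}}{(1+\eta_x^2)^{5/2}}\Big)_{xx}+\f52\Big(\f{\eta_x\eta_{xx}^2}{(1+\eta_x^2)^{7/2}}\Big)_x .
\]
The model is due to Toland \cite{Tol}. For its Cauchy problem see Ambrose and Siegel \cite{AmS}, Wan and Yang \cite{WYlow}, and the references there.

Our subject is the control of \eqref{Hydro} by a pressure supported in a given open set $\omega\subset\T$. For linear water waves, control theory goes back to Reid and Russell \cite{RR}. Alazard, Baldi and Han-Kwan \cite{ABH} proved exact controllability for nonlinear gravity-capillary waves. Their theorem was extended to higher dimensions by Zhu \cite{Zhu}, and to variable bottoms and constant vorticity by Haus and Pasquali \cite{HP}. All these nonlinear results concern small data.

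The closest earlier work is that of Wan and Yang \cite{WY}. To describe it, linearize \eqref{Hydro} at rest:
\begin{equation}\label{Flat}
\eta_t=G_0\psi,\qquad \psi_t+(g+\sigma\p_x^4)\eta=P_{ext},\qquad G_0:=G(0)=|D|\tanh(h|D|).
\end{equation}
This system is dispersive of order $\f52$, and its natural spaces are
\[
\mH^r:=H^{r+\f32}(\T)\times H^r(\T),\qquad\text{with norm }\|\cdot\|_r .
\]
By a Nash--Moser scheme, Wan and Yang obtain exact controllability of \eqref{Hydro} in any time $T$ between states of $\mH^{s_*}$ of size at most $\delta_*(T,\omega)$, where $s_*$ is a large unspecified exponent. They expect that large data could be reached through a stabilization theorem, as in \cite{Al}. The control time would then depend on the data. Li and Yang \cite{LY} have since proved energy decay under a localized feedback, for regular even solutions in deep water whose slope remains small. We know of no earlier controllability result for large data.

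Large data raise three difficulties.
\begin{enumerate}
\item A large solution is not known to exist for the prescribed time, and it is not a perturbation of a solution of \eqref{Flat}.
\item The pressure must be large. It accelerates the surface violently, which could excite Rayleigh--Taylor or parametric instabilities.
\item Estimates for the difference of two solutions lose $\f52$ derivatives, whereas we must approach the rest state in the strong topology of the data.
\end{enumerate}

\subsection{The main result}
The mean of $\eta$ is conserved for every pressure, and we normalize it to be zero. The surface must also lie above the bottom. The state space is therefore
\[
\mO^s:=\Big\{(\eta,\psi)\in\mH^s:\ \int_\T\eta\,dx=0,\ \ \min_\T\eta>-h\Big\},
\]
all functions being real-valued. There is no other obstruction to controllability.

\begin{theorem}\label{t:Main}
Let $s>\f52$ and $T>0$, and let $\omega\subset\T$ be a non-empty open set. For all $u_{in},u_{end}\in\mO^s$ there is a pressure $P_{ext}$, compactly supported in $(0,T)\times\omega$, with the following properties.
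\begin{enumerate}
\item The system \eqref{Hydro} has a unique solution $u\in C([0,T];\mO^s)$ with $u(0)=u_{in}$, and it satisfies $u(T)=u_{end}$.
\item For $k=0,1,2$ we have $u\in C^k([0,T];\mH^{s-\f52k})$ and $P_{ext}\in C^k([0,T];H^{s-\f52k})$.
\end{enumerate}
Moreover, there are $\delta_*,C>0$, independent of the data, such that if $\|u_{in}\|_s+\|u_{end}\|_s<\delta_*$, then $P_{ext}$ can be chosen with
\begin{equation}\label{Cost}
\sum_{k=0}^2\Big(\|P_{ext}\|_{C^k([0,T];H^{s-\f52k})}+\|u\|_{C^k([0,T];\mH^{s-\f52k})}\Big)\le C\big(\|u_{in}\|_s+\|u_{end}\|_s\big).
\end{equation}
\end{theorem}

Thus the smallness hypothesis of \cite[Theorem 1.1]{WY} is removed while the time remains arbitrary, and $s_*$ is replaced by any $s>\f52$. Our proof does not use that theorem. The condition $s>\f52$ is the Sobolev threshold for a Lipschitz velocity. We do not claim that it is optimal, since in deep water the Cauchy problem is well-posed below it \cite{WYlow}. For large data we give no bound on the size of the control.

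\subsection{Ideas of the proof}
The main observation is that the nonlinearity and the nonlocality of \eqref{Hydro}, taken together, let the pressure act outside $\omega$.
\begin{enumerate}
\item Let $\varphi\in C_c^\infty(\omega)$. We use the pressure to add about $\la\varphi$ to $\psi$ during a time $\la^{-2}$, and then remove it. As $\la\to\infty$ the surface does not move, but $\psi$ gains $Q(\eta,\varphi)$. The pulse is stable because the linearized flow grows at most like $e^{C\la^2t}$. We prove this by applying the good unknown of Alinhac only to frequencies above $\la$.
\item Outside the support of $\varphi$, the gain equals $(G(\eta)\varphi)^2/(2+2\eta_x^2)$. By a Runge approximation property of $G(\eta)$, it can be made close to any positive function there.
\item A sequence of pulses then imitates any pressure that is positive outside $\omega$. This brings any state close to rest, up to an additive constant in $\psi$.
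\item Pulses can only raise this constant. We lower it by the Bernoulli effect of an almost steady current, driven by two narrow columns of fluid located in $\omega$.
\item A local controllability theorem and time reversal complete the proof.
\end{enumerate}

Creating new control directions from a nonlinearity is the method of Agrachev and Sarychev \cite{AS}. The scaling in step (1) appears in Glatt-Holtz, Herzog and Mattingly \cite{GHM} and in Nersesyan \cite{Ner}, for semilinear equations controlled through finitely many Fourier modes. The Runge property of nonlocal operators is due to Dipierro, Savin and Valdinoci \cite{DSV}, and we follow the duality proof of Ghosh, Salo and Uhlmann \cite{GSU}. Our paradifferential reduction is modelled on \cite{AM,ABZ} and uses Meyer's telescoping argument. Step (3) uses the regularization argument of Bona and Smith \cite{BS}. The local theorem combines multipliers (compare \cite{Al,LY}), the compactness-uniqueness argument of \cite{BLR}, and Lions' Hilbert Uniqueness Method.

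The paper is arranged as follows. Sections \ref{s:Lin} and \ref{s:Red} linearize and paralinearize the system. Section \ref{s:Well} treats well-posedness. Sections \ref{s:Obs} and \ref{s:Small} prove observability and controllability for small data. Steps (1)--(3) occupy Section \ref{s:Approx}, and Section \ref{s:Full} finishes the proof. Appendix \ref{s:App} lists the standard estimates that we use.

\section{Linearized hydroelastic waves}\label{s:Lin}

After rescaling time we may take $\sigma=1$. We write $P$ for $P_{ext}$, and \eqref{Hydro} as
\[
u_t=X(u)+(0,P).
\]
Fix $0<\gamma<\f14\min\{1,s-\f52\}$ and put $s_0=s-\gamma$, so that $s_0>\f52+3\gamma$. For $M\ge1$ let
\[
\mO_M:=\{u\in\mO^{s_0}:\ \|u\|_{s_0}\le M,\ \ \eta+h\ge1/M\}.
\]
This set is convex, and by mollification its smooth elements are dense in it. Implicit constants may depend on $M$, $g$, $h$ and the Sobolev exponents. The components of the velocity at the surface are
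\[
B=\f{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-\eta_xB,\qquad\text{so that}\quad G(\eta)\psi=B-\eta_xV.
\]
We recall the following classical facts.

\begin{lemma}[see {\cite[Chapter 3]{Lan}}]\label{t:Classical}
Let $\eta$ be Lipschitz with $\min\eta>-h$. Then $G(\eta):H^{\f12}\to H^{-\f12}$ is bounded and symmetric, vanishes on constants, and is coercive on functions of zero mean. The constants are controlled by $\|\eta\|_{W^{1,\infty}}$ and the distance to the bottom, and $G(\eta)$ depends continuously on $\eta\in W^{1,\infty}$. For smooth $u$, the derivative of $G(\eta)\psi$ in a smooth direction $v=(\zeta,w)$ is
\begin{equation}\label{Shape}
\dot G=G(\eta)(w-B\zeta)-\p_x(V\zeta).
\end{equation}
\end{lemma}

We need a smoothing estimate for $R(\eta):=G(\eta)-G_0$ that holds for large $\eta$.

\begin{lemma}\label{t:DN}
Let $(\eta,0)\in\mO_M$, $\psi\in H^{\f12}$ and $\rho>\f52$. Then
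\begin{equation}\label{DN}
\|G(\eta)\psi\|_{H^{-1}}\lesssim\|\psi\|_{L^2},\qquad
\|R(\eta)\psi\|_{H^{\rho-1}}\lesssim\|\eta\|_{H^{\rho+\f32}}\|\psi\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\eta$ and $\psi$ are smooth. The field $(\phi_x\phi_y,\f12\phi_y^2-\f12\phi_x^2)$ is divergence free. Its upward flux is $\int Q\,dx$ through the surface and is non-positive through the bottom. Hence $\|B\|_{L^2}\le\|\psi_x\|_{L^2}$, so $G(\eta):H^1\to L^2$ is bounded. The first estimate follows by duality.

Put $Z=e^{y-ix}$ and $Z'=e^{y'-ix'}$. The function
\[
\mathcal G=\f1{2\pi}\log|Z-Z'|+\f1{2\pi}\log\Big|1-\f{e^{-2h}}{Z\overline{Z'}}\Big|
\]
is a fundamental solution of the Laplacian in $(x',y')$, with $\p_{y'}\mathcal G=0$ on the bottom. If $h=\infty$ the second term is absent. Green's formula on the surface gives
\[
\tfrac12\psi=\mathcal D_\eta\psi-\mathcal S_\eta G(\eta)\psi,
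\]
where $\mathcal S_\eta$ and $\mathcal D_\eta$ have kernels $\mathcal G$ and $(\p_{y'}-\eta_x(x')\p_{x'})\mathcal G$, evaluated at $y=\eta(x)$, $y'=\eta(x')$. Subtracting the same identity for $\eta=0$, we get
\begin{equation}\label{Layer}
\mathcal S_0R(\eta)\psi=(\mathcal D_\eta-\mathcal D_0)\psi-(\mathcal S_\eta-\mathcal S_0)G(\eta)\psi.
\end{equation}

On the surface set $q(x,x')=(Z-Z')/(e^{-ix}-e^{-ix'})$. Then $|q|\ge e^{\min\eta}$, and $q-1$ is the divided difference of $(e^\eta-1)e^{-ix}$ with respect to $e^{-ix}$. The divided difference of $e^{-ikx}$ is, up to sign, a sum of $|k|$ distinct exponentials on $\T^2$ of frequency $O(|k|)$. Different values of $k$ give disjoint sets of frequencies. Therefore
\[
\|q-1\|_{H^{\rho+1}(\T^2)}\lesssim\|e^\eta-1\|_{H^{\rho+\f32}}\lesssim\|\eta\|_{H^{\rho+\f32}},
\]
and the case $\rho=s_0$ bounds $q$ in $C^1$.

The first term of $\mathcal G$ contributes $\f1{2\pi}\log|q|$ to the kernel of $\mathcal S_\eta-\mathcal S_0$. By the Cauchy--Riemann equations, it contributes $-\f1{2\pi}\operatorname{Im}(\p_{x'}q/q)$ to the kernel of $\mathcal D_\eta-\mathcal D_0$. The second term of $\mathcal G$ is smooth for $y,y'\ge-h+1/M$. By (A5), the two kernels are thus $O(\|\eta\|_{H^{\rho+3/2}})$ in $H^{\rho+1}(\T^2)$ and $H^\rho(\T^2)$ respectively.

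A kernel in $H^{a+b}(\T^2)$ with $a,b\ge0$ maps $H^{-b}$ to $H^a$. So the right side of \eqref{Layer} is $O(\|\eta\|_{H^{\rho+3/2}}\|\psi\|_{L^2})$ in $H^\rho$. Finally, $R(\eta)\psi$ has zero mean, and $\mathcal S_0$ has symbol $-(1+e^{-2h|n|})/(2|n|)$ for $n\ne0$.
\end{proof}

With $c_0(p)=(1+p^2)^{-5/2}$, put
\[
c=c_0(\eta_x),\qquad d=c_0'(\eta_x)\eta_{xxx}+\tfrac12c_0''(\eta_x)\eta_{xx}^2,\qquad \ba(u)=(c,d,V,B).
\]
Differentiation in the direction $v=(\zeta,w)$ gives
\begin{equation}\label{EQ}
\dot{\mathbf E}=\p_x^2(c\,\zeta_{xx})+\p_x(d\,\zeta_x),\qquad \dot Q=-Vw_x+B\dot G+BV\zeta_x.
\end{equation}
By \eqref{DN} and (A5), for $u\in\mO_M$ and $\rho>\f52$,
\begin{equation}\label{Coef}
\|c-1\|_{H^{\rho+\f12}}+\|d\|_{H^{\rho-\f32}}+\|V\|_{H^{\rho-1}}+\|B\|_{H^{\rho-1}}\lesssim\|u\|_\rho.
\end{equation}

Let $T_a$ be the self-adjoint paraproduct of Appendix \ref{s:App}. To any coefficients $\ba=(c,d,V,B)$ we attach the operator
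\[
\mA_\ba=\begin{pmatrix}-N&G_0\\-g-L&N^*\end{pmatrix},\qquad
N=G_0T_B+\p_xT_V,\qquad L=\p_x^2T_c\p_x^2+\p_xT_d\p_x .
\]
Thus $N^*=T_BG_0-T_V\p_x$. We write $\mA(u)=\mA_{\ba(u)}$. It is the principal part of the linearized operator.

\begin{proposition}\label{t:Lin}
For smooth $u\in\mO_M$, smooth $v$ and $\rho>\f52$,
\begin{equation}\label{Lin}
\|X'(u)v-\mA(u)v\|_{\rho-\f52}\lesssim\|u\|_\rho\|v\|_\gamma+\|u\|_{s_0}\|v\|_{\rho-3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $(r_1,r_2)=X'(u)v-\mA(u)v$, and note that $\|\zeta\|_{W^{1,\infty}}\lesssim\|v\|_\gamma$. By \eqref{Shape},
\[
r_1=R(\eta)(w-B\zeta)-G_0(B-T_B)\zeta-\p_x(V-T_V)\zeta .
\]
Using \eqref{DN}, \eqref{Coef}, (A2), and then (A4), we have modulo terms that are $O(\|u\|_\rho\|v\|_\gamma)$ in $H^{\rho-1}$,
\[
-r_1\equiv G_0T_\zeta B+\p_xT_\zeta V\equiv T_\zeta(G_0B+V_x).
\]
Translation invariance and \eqref{Shape} with $v=u_x$ give $G(\eta)V=B_x$. Hence
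\[
\p_x(G_0B+V_x)=(G_0^2+\p_x^2)V+G_0R(\eta)V.
\]
The operator $G_0^2+\p_x^2$ is smoothing and $G_0B+V_x$ has zero mean, so $\|G_0B+V_x\|_{H^{\rho-1}}\lesssim\|u\|_\rho$. This proves $\|r_1\|_{H^{\rho-1}}\lesssim\|u\|_\rho\|v\|_\gamma$.

Next put $k=r_1-N\zeta+V\zeta_x$. By \eqref{EQ},
\[
r_2=-\p_x^2(c-T_c)\zeta_{xx}-\p_x(d-T_d)\zeta_x-(V-T_V)w_x+(B-T_B)G_0w+Bk .
\]
The first four terms are $O(\|u\|_\rho\|v\|_\gamma)$ in $H^{\rho-\f52}$, by (A3), \eqref{Coef} and $T_1=I$. Moreover $\|k\|_{L^\infty}\lesssim\|v\|_\gamma$, and $\|k\|_{H^{\rho-5/2}}$ is bounded by the right side of \eqref{Lin}. So (A5) bounds $Bk$.
\end{proof}

\section{Reduction to a paradifferential system}\label{s:Red}

Define $F(u)=X(u)-\mA(u)u$. The system becomes
\begin{equation}\label{Para}
u_t=\mA(u)u+F(u)+(0,P).
\end{equation}
The first components of $\mA_\ba v$ and $F(u)$ have zero mean. We measure differences of coefficients in the norm
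\[
|\ba|_*=\|c\|_{L^\infty}+\|d\|_{H^{-3/2}}+\|V\|_{H^{-1}}+\|B\|_{H^{-1}} .
\]
By (A1), for every $r\in\R$,
\begin{equation}\label{ADiff}
\|(\mA_\ba-\mA_{\tilde\ba})v\|_r\lesssim|\ba-\tilde\ba|_*\,\|v\|_{r+\f52}.
\end{equation}
We also set $\mA(u,\tilde u)=\int_0^1\mA(\theta u+(1-\theta)\tilde u)\,d\theta$. This is the operator $\mA_\ba$ with averaged coefficients.

\begin{lemma}\label{t:Para}
There is $\nu>0$ such that, for all $u,\tilde u\in\mO_M$,
\begin{gather}
|\ba(u)-\ba(\tilde u)|_*\lesssim\|u-\tilde u\|_\gamma,\label{aLip}\\
\|X(u)-X(\tilde u)-\mA(u,\tilde u)(u-\tilde u)\|_\gamma\lesssim\|u-\tilde u\|_\gamma,\label{XLip}\\
\|F(u)\|_{s+\gamma}\lesssim\|u\|_{s_0}^2,\qquad \|F(u)-F(\tilde u)\|_s\lesssim\|u-\tilde u\|_\gamma^\nu .\label{FEst}
\end{gather}
\end{lemma}

\begin{proof}
By Lemmas \ref{t:Classical} and \ref{t:DN} and interpolation, $\ba$ is continuous from $\mO_M$ to $L^\infty$, and $X$ is continuous from $\mO_M$ to distributions. So we may assume that $u$ and $\tilde u$ are smooth.

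By \eqref{Shape} and \eqref{DN}, $\|\dot G\|_{H^{-1}}\lesssim\|v\|_\gamma$. Differentiating the formulas for $c,d,V,B$ and using (A5), we get $|\ba'(u)v|_*\lesssim\|v\|_\gamma$. Integration along a segment gives \eqref{aLip}. In the same way, \eqref{Lin} with $\rho=\f52+\gamma$ gives \eqref{XLip}.

Let $u_j$ be the truncation of $u$ to frequencies $|n|\le2^j$. There is $j_0=j_0(M)$ such that $u_j\in\mO_{2M}$ for $j>j_0$. Redefine $u_{j_0}=0$, and set $v_j=u_{j+1}-u_j$ and $u_j^\theta=u_j+\theta v_j$. Since $X(0)=0$,
\[
F(u)=\sum_{j\ge j_0}\int_0^1\Big[\big(X'(u_j^\theta)-\mA(u_j^\theta)\big)v_j+\big(\mA(u_j^\theta)-\mA(u)\big)v_j\Big]d\theta .
\]
Take $\rho=s+\gamma+\f52$. By \eqref{Lin}, \eqref{ADiff} and \eqref{aLip}, the $\mH^{s+\gamma}$ norm of the bracket is at most a constant times
\[
\|u_j^\theta\|_\rho\|v_j\|_\gamma+\|u\|_{s_0}\|v_j\|_{\rho-3}+\|u-u_j^\theta\|_\gamma\|v_j\|_\rho
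\lesssim\big(2^{j(\f52-s+4\gamma)}+2^{j(2\gamma-\f12)}\big)\|u\|_{s_0}^2 .
\]
Both exponents are negative, which proves the first bound in \eqref{FEst}. Finally, \eqref{ADiff}--\eqref{XLip} give $\|F(u)-F(\tilde u)\|_{\gamma-\f52}\lesssim\|u-\tilde u\|_\gamma$. The second bound follows by interpolation.
\end{proof}

We record two consequences. Since $B$ and $V$ are linear in $\psi$, the function $F(\eta,\la\psi)$ is a polynomial of degree at most two in $\la$. Hence
\begin{equation}\label{FLarge}
\|F(\eta,\la\psi)\|_{s+\gamma}\lesssim\la^2\qquad\text{for }(\eta,\psi)\in\mO_M,\ \la\ge1 .
\end{equation}
Also, the first component of $F(u)$ is $R(\eta)\psi+N\eta$. Hence
\begin{equation}\label{RGain}
R(\eta):H^s\to H^{s+\f12}\ \text{ is bounded whenever }(\eta,0)\in\mO^s .
\end{equation}

\section{Well-posedness of the linear and nonlinear systems}\label{s:Well}

\subsection{The linear system}
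We must allow velocities of size $\la\ge1$, accelerations of size $\la^3$, and jumps in time. We call time-dependent coefficients $\ba$ \emph{$(M,\la)$-admissible} if the following hold.
\begin{enumerate}
\item $c\ge1/M$, $\ \|c\|_{W^{1,\infty}}+\|d\|_{L^\infty}\le M$, and $\|V\|_{W^{1,\infty}}+\|B\|_{W^{1,\infty}}\le M\la$.
\item $\ba$ is piecewise Lipschitz in time for $|\cdot|_*$, with finitely many jumps. Only $V$ and $B$ jump, and the $H^{-1}$ norms of the jumps of $B$ add up to at most $M$.
\item Between the jumps, $B_t=B_1+B_2$ with
\[
\|c_t\|_{L^\infty}+\|d_t\|_{H^{-3/2}}+\|B_1\|_{H^{-1}}\le M\la^2,\qquad\|B_2\|_{L^\infty}\le M\la^3.
\]
\end{enumerate}
For example, suppose that $u(t)\in\mO_M$, that only $\psi$ jumps, and that $\|u_t\|_\gamma$ and the sum of the $H^\gamma$ norms of the jumps are at most $M'$. By \eqref{Coef} and \eqref{aLip}, $\ba(u)$ is then $(M'',1)$-admissible with $M''=M''(M,M')$. So are the coefficients of $\mA(u,\tilde u)$ for two such paths.

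For $z=(z_1,z_2)$ and $v=(\zeta,w)$, let $\{z,v\}=\langle z_2,\zeta\rangle-\langle z_1,w\rangle$, where $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. This form puts $\mH^r$ in duality with $\mH^{-r-\f32}$. Since $G_0$ and $L$ are symmetric,
\begin{equation}\label{Sympl}
\{\mA_\ba z,v\}+\{z,\mA_\ba v\}=0 .
\end{equation}

\begin{lemma}\label{t:Linear}
Let $\ba$ be $(M,\la)$-admissible on a bounded interval, and let $r\in\R$. Then $v_t=\mA_\ba v$ is well-posed in $\mH^r$, and its propagator satisfies
\begin{equation}\label{Prop}
\|S(t,t')v\|_r\le Ce^{C\la^2|t-t'|}\|v\|_r,\qquad C=C(M,r).
\end{equation}
If $\ba_n$ are $(M,\la)$-admissible and $\sup_t|\ba_n-\ba|_*\to0$, then $S_n(t,t')v\to S(t,t')v$ in $\mH^r$ for each $v\in\mH^r$, uniformly in $t,t'$.
\end{lemma}

\begin{proof}
We first estimate regular solutions of $v_t=\mA_\ba v+f$. All constants are independent of $\la$.

\emph{Step 1: the principal part.} With $b=(c-\f1{2M})^{1/2}$, (A4) shows that $T_c-\f1{2M}-T_b^2$ has order $-1$. So for $\mu=\mu(M)$ large, $L_\mu=L+\mu$ satisfies $\langle L_\mu\zeta,\zeta\rangle\simeq\|\zeta\|_{H^2}^2$, and it is an isomorphism $H^2\to H^{-2}$. Since $T_{1/c}L_\mu-\p_x^4$ has order $3$, it is an isomorphism $H^{r+4}\to H^r$ for $r\ge-2$, and by duality for all $r$. Put
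\[
\Gamma=G_0+1,\qquad\mJ=\begin{pmatrix}0&\Gamma\\-L_\mu&0\end{pmatrix},\qquad D_t=\p_t+T_V\p_x .
\]
Then $\mJ:\mH^{r+\f52}\to\mH^r$ is an isomorphism with uniform bounds. By (A1) and (A4), $[T_V\p_x,\Gamma]$ has order $1$, while $\p_tL$ and $[T_V\p_x,L]$ have order $4$. All three have norm $O(\la^2)$. Consequently, for every $k\in\Z$,
\begin{equation}\label{Comm}
\|[D_t,\mJ^k]z\|_r\lesssim\la^2\|z\|_{r+\f52k}.
\end{equation}

\emph{Step 2: the truncated good unknown.} Let $\Pi$ be the projection onto frequencies $|n|>\la$, and set
\[
U=w-T_B\Pi\zeta,\qquad z=(\zeta,U).
\]
Since $\|T_B\Pi\zeta\|_{H^r}\lesssim\la^{-\f12}\|\zeta\|_{H^{r+3/2}}$, we have $\|z\|_r\simeq\|v\|_r$. Between the jumps, $D_tz=\mJ z+(e_1,e_2)$ with
\begin{align*}
e_1&=f_1-U-T_{V_x}\zeta-G_0T_B(1-\Pi)\zeta,\\
e_2&=f_2-T_B\Pi f_1+(\mu-g)\zeta+T_B(1-\Pi)G_0w+T_B\Pi N\zeta-T_V\p_xT_B\Pi\zeta-T_{B_t}\Pi\zeta .
\end{align*}
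On the range of $1-\Pi$, a derivative costs a factor $\la$. The terms $T_B\Pi N\zeta$ and $T_V\p_xT_B\Pi\zeta$ are $O(\la^2\|\zeta\|_{H^{r+1}})$ in $H^r$. By (A1),
\[
\|T_{B_t}\Pi\zeta\|_{H^r}\lesssim\big(\la^2+\la^3\la^{-\f32}\big)\|\zeta\|_{H^{r+\f32}} .
\]
Hence $\|(e_1,e_2)\|_r\lesssim\la^2\|z\|_r+\|f\|_r$ for every $r$.

\emph{Step 3: the energy.} Let $r=\f12+\f52k$ with $k\in\Z$, and put
\[
(y_1,y_2)=\mJ^kz,\qquad \mE=\langle L_\mu y_1,y_1\rangle+\langle\Gamma y_2,y_2\rangle\simeq\|v\|_r^2 .
\]
The contributions of $\mJ$ to $\f d{dt}\mE$ cancel. For the transport term we have
\[
2\langle L_\mu y_1,T_V\p_xy_1\rangle=\big\langle([L,T_V\p_x]-T_{V_x}L_\mu)y_1,y_1\big\rangle,
\]
and likewise for $\Gamma$. With \eqref{Comm} and Step 2, this gives
\[
\Big|\f{d\mE}{dt}\Big|\lesssim\la^2\mE+\|f\|_r\,\mE^{\f12}.
\]
When $B$ jumps by $[B]$, the function $U$ jumps by $-T_{[B]}\Pi\zeta$. So $\mE$ changes by a factor at most $\exp(C\|[B]\|_{H^{-1}})$, and the product of these factors is bounded. Gronwall's lemma now gives the a priori estimate in both time directions.

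By \eqref{Sympl}, the adjoint system is the system itself, and the set $\f12+\f52\Z$ is invariant under $r\mapsto-r-\f32$. The usual duality argument therefore gives existence, uniqueness and \eqref{Prop} for these $r$. The other values of $r$ follow by interpolation. The last assertion holds for smooth $v$ by Duhamel's formula and \eqref{ADiff}, and then for all $v$ by density.
\end{proof}

\subsection{The nonlinear system}

\begin{proposition}\label{t:Cauchy}
Let $u_{in}\in\mO^s$ and $P\in C([0,T];H^s)$.
\begin{enumerate}
\item There is a unique maximal solution of \eqref{Hydro} with $u(0)=u_{in}$ that is continuous with values in $\mO^s$. It can be continued as long as it stays in some $\mO_M$.
\item If it exists on $[0,T]$, then so do the solutions with nearby data and the same pressure. They depend continuously on the data in $C([0,T];\mH^s)$.
\item The solution is $C^1$ with values in $\mH^{s-\f52}$, and $\ba(u)$ is $C^1$ for $|\cdot|_*$. If $P$ is $C^1$ with values in $H^{s-\f52}$, then $u$ is $C^2$ with values in $\mH^{s-5}$.
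\end{enumerate}
\end{proposition}

\begin{proof}
Here constants may also depend on $P$ and $T$. Choose $M'=M'(M,P)$ so that
\begin{equation}\label{Mprime}
\|\mA(u)z+F(u)+(0,P(t))\|_\gamma\le M'\qquad\text{for all }u,z\in\mO_M .
\end{equation}
Lemma \ref{t:Linear} then applies with $\la=1$ along any solutions $u,\tilde u$ with values in $\mO_M$. From \eqref{Para}, \eqref{FEst} and \eqref{XLip} we obtain
\begin{equation}\label{Apriori}
\|u(t)\|_s\lesssim1+\|u(0)\|_s,\qquad\|u(t)-\tilde u(t)\|_\gamma\lesssim\|u(0)-\tilde u(0)\|_\gamma .
\end{equation}
In particular, solutions are unique.

For existence, take $M$ with $u_{in}\in\mO_{M/2}$. Consider the closed convex set of $u\in C([0,\tau];\mO_M)$ with $\|u_t\|_\gamma\le M'$. Map $u$ to the solution $z$ of
\begin{equation}\label{zEq}
z_t=\mA(u)z+F(u)+(0,P),\qquad z(0)=u_{in}.
\end{equation}
Then $\|z\|_s+\|z_t\|_{s-\f52}$ is uniformly bounded. By interpolation $z(t)\in\mO_M$ if $\tau$ is small, and then $\|z_t\|_\gamma\le M'$ by \eqref{Mprime}. The map has relatively compact range in $C([0,\tau];\mH^{s_0})$, and it is continuous by Lemmas \ref{t:Para} and \ref{t:Linear}. Schauder's theorem gives a fixed point, which lies in $C([0,\tau];\mH^s)$. As $\tau$ depends only on $M$, $\|u_{in}\|_s$ and $P$, the continuation criterion follows from \eqref{Apriori}.

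For (2), let $u([0,T])\subset\mO_{M/2}$ and $u_n(0)\to u(0)$ in $\mO^s$. As long as $u_n$ stays in $\mO_M$, \eqref{Apriori} and interpolation show that $\|u_n-u\|_{s_0}$ is uniformly small for large $n$. So $u_n$ exists on $[0,T]$ and tends to $u$ in $C([0,T];\mH^{s_0})$. Duhamel's formula, \eqref{FEst} and the last part of Lemma \ref{t:Linear} give convergence in $C([0,T];\mH^s)$.

The first claim in (3) follows from \eqref{Para}. The formulas for $\ba'(u)v$ and $X'(u)v$ extend to $u\in\mO^s$. By Lemma \ref{t:Para} and \eqref{Lin} with $\rho=s$, they satisfy, locally uniformly in $u$,
\begin{equation}\label{Deriv}
|\ba'(u)v|_*+\|X'(u)v\|_{s-5}\lesssim\|v\|_{s-\f52}.
\end{equation}
They are continuous in $u$ when $v$ is smooth, hence jointly continuous in $(u,v)$. The chain rule gives the remaining claims.
\end{proof}

\section{Observability of the linear system}\label{s:Obs}

From now on we fix an open arc $I$ with $\overline I\subset\omega$ and $\overline I\ne\T$, and a function $\chi\in C_c^\infty(\omega)$ equal to $1$ near $\overline I$. We put $K=\T\setminus I$.

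Let $s'=-s-\f32$ and $J=[T/3,2T/3]$. For small $\ep>0$, let $\mK_\ep$ be the set of $u\in C([0,T];\mO^{s_0})$ with
\[
\|u\|_{L^\infty\mH^s}\le\ep,\qquad\|u_t\|_{L^\infty\mH^{s-5/2}}\le\ep .
\]

\begin{lemma}\label{t:Obs}
There are $\ep_0,C>0$ with the following property. Let $u\in\mK_{\ep_0}$, and let $v=(\zeta,w)\in C([0,T];\mH^{s'})$ solve $v_t=\mA(u)v$, with $w(T)$ of zero mean. Then
\[
\|v(T)\|_{s'}^2\le C\int_J\|\chi\zeta(t)\|_{H^{-s}}^2\,dt .
\]
\end{lemma}

\begin{proof}
We first prove, for $u\in\mK_\ep$ with $\ep$ small, the weaker bound
\begin{equation}\label{WeakObs}
\|v(T)\|_{s'}^2\lesssim\int_J\|\chi\zeta\|_{H^{-s}}^2\,dt+\sup_t\|v\|_{s'-\f12}^2 .
\end{equation}
We may assume that $v(T)$ is smooth. Let $\Lambda=(1-\p_x^2)^{1/2}$, $p=\Lambda^{-s}\zeta$ and $q=\Lambda^{s'}w$. By \eqref{Coef}, (A1) and (A4),
\[
p_t=\Lambda^{\f52}q+e_1,\qquad q_t=-T_c\Lambda^{\f52}p+e_2,\qquad
\|e_i\|_{H^{-3/2}}\lesssim\ep\|v\|_{s'}+\|v\|_{s'-\f12}.
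\]
Put $\mathcal R=\sup_t\big(\ep\|v\|_{s'}^2+\|v\|_{s'}\|v\|_{s'-\f12}\big)$.

Let $m$ be a smooth function on $\T$. Then $\Lambda^{\f52}m\Lambda^{-\f52}\p_x=m\p_x+\f52m'$ modulo an operator of order $-1$. By (A3) and (A4), $\Lambda^{\f52}T_{c-1}m\Lambda^{-\f52}\p_x$ differs from $T_{(c-1)m}\p_x$ by an operator of norm $O(\ep)$ on $L^2$. The symmetric part of $T_{(c-1)m}\p_x$ also has norm $O(\ep)$. Hence
\[
\f d{dt}\langle q,m\p_x\Lambda^{-\f52}p\rangle=-\int_\T m'\Big(2p^2+\f12q^2\Big)dx+O(\mathcal R).
\]
In the same way,
\[
\f d{dt}\langle q,\chi^2\Lambda^{-\f52}p\rangle=\int_\T\chi^2(q^2-p^2)\,dx+O(\mathcal R).
\]
Both differentiated quantities are $O(\mathcal R)$. Choose $m'=1-k\chi^2$ with $k=2\pi/\int\chi^2$, and integrate over $J$. We get
\[
\int_J\int_\T\Big(2p^2+\f12q^2\Big)dx\,dt=\f{5k}2\int_J\int_\T\chi^2p^2\,dx\,dt+O(\mathcal R).
\]
Now $\|\chi p\|_{L^2}\le\|\chi\zeta\|_{H^{-s}}+C\|v\|_{s'-1}$, and $\|v(t)\|_{s'}\simeq\|v(T)\|_{s'}$ by \eqref{Prop}. For small $\ep$ this gives \eqref{WeakObs}.

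Suppose that the lemma is false. Then there are $u_n\in\mK_{1/n}$ and corresponding solutions $v_n$ with $\|v_n(T)\|_{s'}=1$ and $\int_J\|\chi\zeta_n\|_{H^{-s}}^2dt\to0$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];\mH^{s'-\f12})$ to some $v=(\zeta,w)$. This limit is non-zero by \eqref{WeakObs}. It solves \eqref{Flat} with zero pressure, and $\zeta=0$ on $J\times I$. We can write
\[
\zeta=a_0+\sum_{n\ge1}\sum_\pm\big(a_n^\pm e^{inx}+a_{-n}^\pm e^{-inx}\big)e^{\pm i\mu_nt},\qquad\mu_n^2=(g+n^4)\,n\tanh(hn).
\]
Test against functions in $C_c^\infty(I)$ and apply (A6). It follows that $a_0$ and all the functions $a_n^\pm e^{inx}+a_{-n}^\pm e^{-inx}$ vanish on $I$. Thus $\zeta=0$. By \eqref{Flat}, $w$ is constant in $(t,x)$, and so $w=0$ since $w(T)$ has zero mean. This is a contradiction.
\end{proof}

\section{Controllability for small data}\label{s:Small}

By a \emph{control} on $[0,\tau]$ we mean a pressure in $\bigcap_{k=0}^2C^k([0,\tau];H^{s-\f52k})$ with compact support in $(0,\tau)\times\omega$. Controls can be concatenated.

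\begin{proposition}\label{t:Local}
For each $T>0$ there is $\delta_*>0$ such that, if $u_{in},u_{end}\in\mO^s$ and $\delta:=\|u_{in}\|_s+\|u_{end}\|_s<\delta_*$, then some control on $[0,T]$ steers $u_{in}$ to $u_{end}$ and satisfies \eqref{Cost}.
\end{proposition}

\begin{proof}
Let $Y\subset\mH^{s'}$ be the subspace where the second component has zero mean. Let $\mH_0^s\subset\mH^s$ be the subspace where the first component has zero mean. The form $\{\cdot,\cdot\}$ identifies $\mH_0^s$ with the dual of $Y$. Fix a non-negative $\vartheta\in C_c^\infty(0,T)$ equal to $1$ on $J$.

Let $u\in\mK_\ep$ with $\ep\le\ep_0$, and let $S$ be the propagator of $\mA(u)$. For $y\in Y$ put
\[
(\zeta,w)(t)=S(t,T)y,\qquad P_y=\vartheta\chi\Lambda^{-2s}(\chi\zeta),\qquad W_uy=\int_0^TS(T,t)(0,P_y(t))\,dt\in\mH_0^s .
\]
By \eqref{Sympl} and Lemma \ref{t:Obs},
\[
\{W_uy,y\}=\int_0^T\vartheta\,\|\chi\zeta\|_{H^{-s}}^2\,dt\gtrsim\|y\|_{s'}^2 .
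\]
By the Lax--Milgram theorem, $W_u:Y\to\mH_0^s$ is invertible, uniformly in $u$. Take
\[
y=W_u^{-1}\Big(u_{end}-S(T,0)u_{in}-\int_0^TS(T,t)F(u(t))\,dt\Big).
\]
The solution $z$ of \eqref{zEq} with $P=P_y$ then satisfies $z(T)=u_{end}$. By \eqref{FEst},
\[
\|y\|_{s'}+\|z\|_{L^\infty\mH^s}+\|z_t\|_{L^\infty\mH^{s-5/2}}\le C_0(\delta+\ep^2).
\]
With $\ep=2C_0\delta$ and $\delta$ small, the map $u\mapsto z$ sends $\mK_\ep$ into itself.

The set $\mK_\ep$ is convex and compact in $C([0,T];\mH^{s_0})$. If $u_n\to u$ in it, then $F(u_n)\to F(u)$ in $C([0,T];\mH^s)$, and the propagators converge strongly. So $W_{u_n}\to W_u$ strongly. The inverses converge strongly as well, being uniformly bounded. Hence $u\mapsto z$ is continuous, and Schauder's theorem gives a fixed point $u\in C([0,T];\mO^s)$. It solves \eqref{Hydro} and joins $u_{in}$ to $u_{end}$.

By Proposition \ref{t:Cauchy}(3) and \eqref{ADiff}, the function $S(t,T)y$ is $C^k$ with values in $\mH^{s'-\f52k}$ for $k\le2$, with norm $O(\delta)$. Thus $P_y$ is a control and satisfies its part of \eqref{Cost}. The bound for $u_{tt}=X'(u)u_t+(0,\p_tP_y)$ follows from \eqref{Deriv}.
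\end{proof}

\section{Approximate controllability for large data}\label{s:Approx}

For $u_0,u_1\in\mO^s$ and $\tau\ge0$, we write
\[
u_0\reach{\tau}u_1
\]
if, for every $\ep>0$, some control steers $u_0$ in time less than $\tau+\ep$ to within $\ep$ of $u_1$ in $\mH^s$. The set of such $u_1$ is closed in $\mO^s$. The relation is preserved when the same constant is added to both potentials. By Proposition \ref{t:Cauchy}(2),
\[
u_0\reach{\tau}u_1\ \text{ and }\ u_1\reach{\tau'}u_2\qquad\text{imply}\qquad u_0\reach{\tau+\tau'}u_2 .
\]

\subsection{Short pulses}

\begin{lemma}\label{t:Pulse}
Let $u_0=(\eta_0,\psi_0)\in\mO^s$ and $\varphi\in C_c^\infty(\omega)$, and let $p\in H^s$ have compact support in $\omega$. Then $u_0\reach{0}u_0+(0,Q(\eta_0,\varphi)+p)$.
\end{lemma}

\begin{proof}
By \eqref{RGain}, $f:=Q(\eta_0,\varphi)+p$ belongs to $H^s$. Fix $b\in C_c^\infty(0,1)$ with $\int b^2=1$, and let $b_\la(t)=b(\la^2t)$ for $\la\ge1$. On $[0,\la^{-2}]$ we use the control
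\[
P=\la(\p_tb_\la)\varphi+\la^2b_\la^2\,p .
\]
Let $u$ be the solution issued from $u_0$, and put
\[
\tilde u=(\eta,\tilde\psi)=u-(0,\la b_\la\varphi),\qquad u^*(t)=u_0+(0,f)\int_0^t\la^2b_\la^2\,dt' .
\]
Choose $M$, independent of $\la$, with $u^*(t)\in\mO_{M/2}$ for all $t$. We work on any interval $[0,t_1]\subset[0,\la^{-2}]$ on which $u$ exists and $\tilde u\in\mO_M$. All constants are independent of $\la$ and $t_1$.

\emph{Step 1: convergence in a weak norm.} Since $G(\eta)\psi$ is linear and $Q(\eta,\psi)$ is quadratic in $\psi$, the equations give
\begin{equation}\label{PulseEq}
\|\eta_t\|_{H^{s_0-1}}\lesssim\la,\qquad
\big\|\tilde\psi_t-\la^2b_\la^2\big(Q(\eta,\varphi)+p\big)\big\|_{H^\gamma}\lesssim\la .
\end{equation}
Thus $\|\eta-\eta_0\|_{H^{s_0-1}}\lesssim\la^{-1}$. By \eqref{aLip} and (A5), $\|Q(\eta,\varphi)-Q(\eta_0,\varphi)\|_{H^{-1}}\lesssim\la^{-1}$. Integrating the second bound in \eqref{PulseEq}, we obtain
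\begin{equation}\label{PulseWeak}
\|\tilde u(t)-u^*(t)\|_{-1}\lesssim\la^{-1}.
\end{equation}

\emph{Step 2: compactness in $\mH^s$.} We have $B(u)=B(\tilde u)+\la b_\la B(\eta,\varphi)$, and similarly for $V$. So
\[
\p_tB(u)=\big[\p_tB(\tilde u)+\la b_\la\p_tB(\eta,\varphi)\big]+\la(\p_tb_\la)B(\eta,\varphi).
\]
By \eqref{aLip} and \eqref{PulseEq}, the bracket is $O(\la^2)$ in $H^{-1}$, and $\|c_t\|_{L^\infty}+\|d_t\|_{H^{-3/2}}\lesssim\la$. The last term is $O(\la^3)$ in $L^\infty$. Together with \eqref{Coef}, this shows that $\ba(u)$ is $(C,\la)$-admissible. Since $t_1\le\la^{-2}$, Lemma \ref{t:Linear} bounds its propagator uniformly on $\mH^s$ and on $\mH^{s+\gamma}$. By \eqref{Para},
\[
\tilde u_t=\mA(u)\tilde u+(0,\la^2b_\la^2p)+k,\qquad k=\la b_\la(G_0\varphi,N^*\varphi)+F(u),
\]
and $\|k\|_{s+\gamma}\lesssim\la^2$ by \eqref{FLarge}.

Split $u_0$ and $p$ into a smooth part and a small part, and apply Duhamel's formula. For each $\ep>0$, we find that $\tilde u(t)$ lies within $\ep$, in $\mH^s$, of a ball of $\mH^{s+\gamma}$ whose radius is independent of $\la$ and $t$. So all the states $\tilde u(t)$ lie in one compact subset of $\mH^s$. The same is true of the states $u^*(t)$.

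Therefore \eqref{PulseWeak} improves to $\sup_t\|\tilde u-u^*\|_s\to0$ as $\la\to\infty$, uniformly in $t_1$. For large $\la$, a continuity argument and Proposition \ref{t:Cauchy}(1) allow us to take $t_1=\la^{-2}$. At that time $u=\tilde u$ and $u^*=u_0+(0,f)$.
\end{proof}

\subsection{Runge approximation}
Let $H^s(K)$ be the space of restrictions of $H^s$ functions to the closed arc $K=\T\setminus I$.

\begin{lemma}\label{t:Runge}
If $(\eta,0)\in\mO^s$, then $\{(G(\eta)\varphi)|_K:\varphi\in C_c^\infty(I)\}$ is dense in $H^s(K)$.
\end{lemma}

\begin{proof}
Suppose first that $\eta=0$. A functional annihilating this set is a distribution $f\in H^{-s}$ with $f=G_0f=0$ on $I$. The harmonic extension of $f$ is smooth up to $I$ and has zero Cauchy data there. It therefore vanishes, and $f=0$. By the Hahn--Banach theorem, this proves the flat case for every depth and every arc.

In general, the map $z=x+iy\mapsto e^{-iz}$ takes the fluid to a doubly connected domain, or to a Jordan domain punctured at $0$. Hence there is a conformal map $\Psi$ from the fluid onto some $\T\times(-h',0)$, with $h'\in(0,\infty]$ and $\Psi(z)-z$ periodic and bounded. By the Kellogg--Warschawski theorem \cite[Chapter 3]{Pom}, it extends to a $C^1$ diffeomorphism of the closures. Put $\kappa(x)=\Psi(x+i\eta(x))$.

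The normal derivative of $\operatorname{Re}\Psi$ vanishes on the boundary. So $k=\kappa-x\in C^1$ satisfies $G(\eta)k=\eta_x$, that is,
\[
G_0k=\eta_x-R(\eta)k .
\]
By \eqref{DN} we get $k\in H^s$, and then $k\in H^{s+\f32}$ by \eqref{RGain}. By (A5) and (A7), the map $f\mapsto\kappa'\,(f\circ\kappa)$ is an isomorphism of $H^s$. Conformal invariance gives
\[
G(\eta)(f\circ\kappa)=\kappa'\,\big(|D|\tanh(h'|D|)f\big)\circ\kappa .
\]
By the flat case on the arc $\kappa(I)$, the functions $G(\eta)(f\circ\kappa)$ with $f\in C_c^\infty(\kappa(I))$ are dense in $H^s(K)$. Each $f\circ\kappa$ is a limit in $H^{s+1}$ of functions in $C_c^\infty(I)$. Since $G(\eta):H^{s+1}\to H^s$ is bounded by \eqref{RGain}, the lemma follows.
\end{proof}

\begin{proposition}\label{t:Kick}
Let $u\in\mO^s$, and let $f\in H^s$ be positive on $K$. Then $u\reach{0}u+(0,f)$.
\end{proposition}

\begin{proof}
By Lemma \ref{t:Runge}, there are $\varphi_n\in C_c^\infty(I)$ with $G(\eta)\varphi_n\to\sqrt{2(1+\eta_x^2)f}$ in $H^s(K)$. As $\varphi_n$ vanishes near $K$, we get $Q(\eta,\varphi_n)\to f$ in $H^s(K)$. Put $p_n=\chi(f-Q(\eta,\varphi_n))$. Then
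\[
f-Q(\eta,\varphi_n)-p_n=(1-\chi)\big(f-Q(\eta,\varphi_n)\big)\to0\quad\text{in }H^s(\T),
\]
and Lemma \ref{t:Pulse} concludes the proof.
\end{proof}

\subsection{Imitating a pressure of arbitrary support}
By a \emph{smooth motion} we mean a path $\bar u=(\bar\eta,\bar\psi):[0,\tau]\to\mO^s$, smooth in $(t,x)$, with $\bar\eta_t=G(\bar\eta)\bar\psi$. It solves \eqref{Hydro} with the smooth pressure $\bar P$ defined by the second equation. This pressure need not be supported in $\omega$.

\begin{lemma}\label{t:Track}
Let $u_0\in\mO^s$, and let $\bar u^n$ be smooth motions on $[0,\tau]$ that all end at the same state $u_1$. Put $A_n=1+\sup_t\|\bar u^n\|_{s+\f52}$. Assume that $\bar u^n(t)\in\mO_M$ and $\|\p_t\bar u^n\|_\gamma\le M$, and that
\begin{equation}\label{BonaSmith}
\|u_0-\bar u^n(0)\|_s+A_n\|u_0-\bar u^n(0)\|_\gamma\to0 .
\end{equation}
Then there are states $u_1^n\to u_1$ in $\mO^s$ and constants $C_n$ such that $u_0\reach{\tau}u_1^n+(0,C_n)$ for large $n$. If $\bar P^n>0$ on $[0,\tau]\times K$, we can take $C_n=0$.
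\end{lemma}

\begin{proof}
We omit the superscript $n$, and implicit constants are independent of $n$. Given a partition $0=t_0<\dots<t_m=\tau$, put
\[
f_j=\int_{t_{j-1}}^{t_j}\bar P\,dt,\qquad
\hat u(t)=\bar u(t)-\Big(0,\int_{t_{j-1}}^t\bar P\,dt'\Big)\quad(t_{j-1}\le t<t_j),\qquad\hat u(\tau)=u_1 .
\]
Then $\hat u$ jumps by $(0,f_j)$ at $t_j$, and $\hat u_t=X(\bar u)$ between the jumps. As $\bar u$ is smooth, we can take the partition so fine that
\[
\|\hat u-\bar u\|_{s+\f52}+\|X(\hat u)-X(\bar u)\|_s\le(nA_n)^{-1}\qquad\text{on }[0,\tau].
\]
Since $(0,\bar P)=\bar u_t-X(\bar u)$, we also have $\sum_j\|f_j\|_{H^\gamma}\lesssim1$.

Let $u$ start from $u_0$, solve $u_t=X(u)$ between the times $t_j$, and jump by $(0,f_j)$ at $t_j$. The difference $v=u-\hat u$ is continuous, and
\[
v_t=X(u)-X(\hat u)+e,\qquad\|e\|_s\le(nA_n)^{-1}.
\]
Let $n$ be large. As long as $\|v\|_s$ stays below a fixed small constant, $u$ and $\hat u$ lie in $\mO_{2M}$. The coefficients of $\mA(u)$ and $\mA(u,\hat u)$ are then $(C,1)$-admissible. By \eqref{XLip}, Lemma \ref{t:Linear} and Gronwall's lemma,
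\[
\sup_t\|v\|_\gamma\lesssim\|v(0)\|_\gamma+(nA_n)^{-1}=o(A_n^{-1}).
\]
Next write
\[
v_t=\mA(u)v+(\mA(u)-\mA(\hat u))\hat u+F(u)-F(\hat u)+e .
\]
By \eqref{ADiff} and Lemmas \ref{t:Para} and \ref{t:Linear},
\[
\sup_t\|v\|_s\lesssim\|v(0)\|_s+A_n\sup_t\|v\|_\gamma+\sup_t\|v\|_\gamma^\nu+n^{-1}\to0 .
\]
By a continuity argument, $u$ exists on $[0,\tau]$ for large $n$, and its value $u_1^n$ after the last jump tends to $u_1$.

If $\bar P>0$ on $[0,\tau]\times K$, then Proposition \ref{t:Kick} applies to each jump, and so $u_0\reach{\tau}u_1^n$. Otherwise, add a large constant to each $f_j$. This only adds a constant to the final potential.
\end{proof}

Taking a constant sequence in Lemma \ref{t:Track}, we obtain for every smooth motion
\begin{equation}\label{Positive}
\bar P>0\ \text{ on }[0,\tau]\times K\qquad\Longrightarrow\qquad\bar u(0)\reach{\tau}\bar u(\tau).
\end{equation}

\section{Controllability of the full hydroelastic waves}\label{s:Full}

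\subsection{Bringing the fluid to rest}

\begin{lemma}\label{t:Rest}
For every $u_0\in\mO^s$ and $\tau>0$, some control steers $u_0$ in time at most $3\tau$ exactly to a state $(0,C)$ with $C\in\R$.
\end{lemma}

\begin{proof}
By Proposition \ref{t:Kick}, $u_0\reach{0}(\eta_0,C_0)$ for any constant $C_0>\max\psi_0$. We now apply Lemma \ref{t:Track} to the state $(\eta_0,0)$.

Let $\eta_0^n$ be the truncation of $\eta_0$ to frequencies at most $n$. For large $n$ it stays uniformly away from the bottom. Let $\theta:[0,\tau]\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ near $\tau$. Define a smooth motion from $(\eta_0^n,0)$ to $0$ by
\begin{equation}\label{Motion}
\bar\eta^n=\theta(t)\eta_0^n,\qquad G(\bar\eta^n)\bar\psi^n=\bar\eta^n_t,\qquad\int_\T\bar\psi^n\,dx=0 .
\end{equation}
By coercivity, $\bar\psi^n$ is bounded in $H^{\f12}$. Since $G_0\bar\psi^n=\bar\eta_t^n-R(\bar\eta^n)\bar\psi^n$, Lemma \ref{t:DN} gives $\|\bar u^n\|_\rho\lesssim\|\eta_0^n\|_{H^{\rho+3/2}}$ for $\rho>\f52$. Hence the motions stay in a fixed $\mO_M$, and $A_n\lesssim n^{5/2}$. By \eqref{Shape},
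\[
G(\bar\eta^n)\big(\bar\psi^n_t-B\bar\eta^n_t\big)=\bar\eta^n_{tt}+\p_x(V\bar\eta^n_t).
\]
So $\bar\psi_t^n$ is bounded in $H^{\f12}$, and $\p_t\bar u^n$ is bounded in $\mH^\gamma$. Finally, \eqref{BonaSmith} holds because $\eta_0^n\to\eta_0$ in $H^{s+\f32}$ and
\[
n^{\f52}\|\eta_0-\eta_0^n\|_{H^{\gamma+\f32}}\lesssim n^{\f52+\gamma-s}\to0 .
\]

Let $\delta_*$ be given by Proposition \ref{t:Local} for the time $\tau$. By Lemma \ref{t:Track}, we can reach in time less than $2\tau$ a state within $\delta_*$ of some $(0,C)$. The system is invariant under adding constants to $\psi$, so Proposition \ref{t:Local} steers this state to $(0,C)$ in time $\tau$.
\end{proof}

\subsection{The additive constant in the potential}
The constant $C$ does not affect the velocity, but Theorem \ref{t:Main} prescribes $\psi$ itself. The following motion will be used to lower $C$.

\begin{lemma}\label{t:Pump}
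There are $m,\mu,A>0$ with $\mu m>2A$, and a smooth motion $(\eta,\psi)$ on $[0,m]$, such that
\[
|\psi|<A,\qquad\psi_t-Q(\eta,\psi)>\mu\qquad\text{on }[0,m]\times K .
\]
\end{lemma}

\begin{proof}
Fix $x_1<x_2$ in $I$. Let $\beta\in C_c^\infty(-1,1)$ take values in $[0,1]$ and equal $1$ on $[-\f12,\f12]$. Let $\varrho\in C_c^\infty(-\f12,\f12)$ be non-negative with integral $1$. For small $\ep>0$ and $0\le t\le m$, put
\[
\xi(t,x)=\beta\Big(\f{x-x_1}\ep\Big)+\beta\Big(\f{x-x_2}\ep\Big)+\f{m-t}\ep\,\varrho\Big(\f{x-x_1}\ep\Big)+\f t\ep\,\varrho\Big(\f{x-x_2}\ep\Big).
\]
Its mean $\bar\xi=\f m{2\pi}+O(\ep)$ does not depend on $t$. Let $\eta=\xi-\bar\xi$. We shift the vertical coordinate so that the surface is $y=\xi$ and the bottom is $y=-\ell$, with $\ell=h-\bar\xi$. If $h=\infty$, then $\ell=\infty$ and we fix $m$. If $h<\infty$, we fix $\ell\in(0,h)$, and this determines $m=2\pi(h-\ell)+O(\ep)$. Let $\psi$ solve $G(\eta)\psi=\eta_t$ and vanish at a fixed point of $K$.

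\emph{Step 1: the flow below $y=\f12$ is almost steady.} Let $\Theta$ be the stream function, with $\Theta_y=\phi_x$ and $\Theta_x=-\phi_y$, normalized to vanish on the surface over $K$. Its trace $\Theta_0(x)$ on the surface satisfies $\Theta_0'=-\xi_t$. So $\Theta_0$ is independent of $t$ and takes values in $[0,1]$. It equals the indicator function of $[x_1,x_2]$ outside the intervals $|x-x_i|<\ep/2$.

The function $\Theta$ is constant on the bottom, or at $y=-\infty$, and this constant is its mean on every horizontal line below $y=0$. The same holds for $\Theta_t$. By the strong maximum principle, both functions attain their extrema on the upper boundary. This applies to the whole fluid and to its part below any level $y_0>0$. In particular $0\le\Theta\le1$.

We have $|\xi_{xx}|\lesssim\ep^{-3}$ and $|\Theta_0''|\lesssim\ep^{-2}$. With $k=\ep^{-4}$, the functions
\[
\Theta_0(x)\pm2\big(1-e^{-k(\xi-y)}\big)
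\]
are therefore superharmonic and subharmonic, respectively, in the layer $0<\xi-y<1/k$. They bound $\Theta$ from above and below on the boundary of this layer, hence inside it. Thus $|\Theta_y|\le2\ep^{-4}$ on the surface.

On the surface we also have $\Theta_t=-\xi_t\Theta_y$. So $|\Theta_t|\lesssim\ep^{-5}$ throughout the fluid, and $\Theta_t=0$ on the part of the surface where $\xi<1$. The fluid between $y=0$ and $y=1$ lies in the strips $|x-x_i|<\ep$. In each of them, compare $\pm\Theta_t$ with the positive harmonic function
\[
C\ep^{-5}\cos\Big(\f{x-x_i}\ep\Big)\,\f{\cosh((y-\f12)/\ep)}{\cosh(1/(2\ep))}.
\]
This gives $|\Theta_t|\lesssim\ep^{-5}e^{-1/(2\ep)}$ at height $y=\f12$, and hence everywhere below it.

\emph{Step 2: the current over $K$.} On $K$ we have $\psi_x=\Theta_y|_{y=0}=|D|\coth(\ell|D|)\big(\Theta|_{y=0}\big)$, where the multiplier is taken to be zero on constants. Away from $x=0$, its convolution kernel is
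\[
k_\ell(x)=-\f1{2\pi\ell}-\f\pi{4\ell^2}\sum_{j\in\Z}\sinh^{-2}\Big(\f{\pi(x+2\pi j)}{2\ell}\Big),\qquad
k_\infty(x)=-\f1{4\pi\sin^2(x/2)} .
\]
The function $\Theta|_{y=0}$ takes values in $[0,1]$, and it equals the indicator function of $[x_1,x_2]$ outside the intervals $|x-x_i|<\ep$. With Step 1, it follows that as $\ep\to0$,
\[
\psi_x\to W(x):=\int_{x_1}^{x_2}k_\ell(x-x')\,dx'<0,\qquad\psi_{xt}\to0,\qquad\psi_t\to0,
\]
uniformly on $[0,m]\times K$. On $K$ we have $\eta_x=G(\eta)\psi=0$, so $-Q=\f12\psi_x^2$. For small $\ep$, the two pointwise inequalities therefore hold with
\[
\mu=\tfrac14\min_KW^2,\qquad A=4\pi\max_K|W| .
\]

It remains to arrange $\mu m>2A$. If $h=\infty$, then $W$ does not depend on $m$, and we take $m$ large. If $h<\infty$, then $\ell W\to-(x_2-x_1)/(2\pi)$ uniformly on $K$ as $\ell\to0$. So $\mu m\simeq\ell^{-2}$ and $A\simeq\ell^{-1}$, and we take $\ell$ small. In both cases $\ep$ is chosen last.
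\end{proof}

\begin{lemma}\label{t:Const}
For all $C\in\R$ and $\tau>0$, we have $0\reach{\tau}(0,C)$.
\end{lemma}

\begin{proof}
Let $(\eta,\psi)$ be the motion of Lemma \ref{t:Pump}. As in \eqref{Motion}, join $0$ to $(\eta(0),0)$, and $(\eta(m),0)$ to $0$, by smooth motions of duration $\tau/3$. Adding a large multiple of $t$ to their potentials makes their pressures positive. By \eqref{Positive}, there are constants $C_1,C_2$ with
\[
0\reach{\tau/3}(\eta(0),C_1),\qquad(\eta(m),0)\reach{\tau/3}(0,C_2).
\]
For large $\la$, consider the smooth motion
\[
\bar u(t)=\big(\eta(\la t),\ \la[\psi(\la t)+A-\mu\la t]\big),\qquad0\le t\le m/\la .
\]
Its pressure is $\la^2(\psi_t-Q(\eta,\psi)-\mu)+g\eta+\mathbf E(\eta)$, evaluated at time $\la t$. This is positive on $K$. The functions $A+\psi(0)$ and $A-\psi(m)$ are also positive on $K$. By Proposition \ref{t:Kick} and \eqref{Positive},
\[
(\eta(0),0)\reach{0}\bar u(0)\reach{m/\la}\bar u(m/\la)\reach{0}\big(\eta(m),\la(2A-\mu m)\big).
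\]
Take $\la$ so large that $m/\la\le\tau/3$ and $C':=C_1+C_2+\la(2A-\mu m)<C$. Then $0\reach{\tau}(0,C')$, and $(0,C')\reach{0}(0,C)$ by Proposition \ref{t:Kick}.
\end{proof}

\subsection{Proof of Theorem \ref{t:Main}}
Let $\tau=T/12$. By Lemma \ref{t:Rest}, any state of $\mO^s$ can be steered to some $(0,C)$ in time at most $3\tau$. Lemma \ref{t:Const}, applied to $-C$, gives $(0,C)\reach{\tau}0$. So in a further time less than $2\tau$ we enter the ball where Proposition \ref{t:Local} applies, and that proposition brings us to $0$ in time $\tau$. We then stay at rest. Thus every state of $\mO^s$ can be steered to $0$ in time $T/2$.

The system \eqref{Hydro} is invariant under $(\eta,\psi,P)(t)\mapsto(\eta,-\psi,P)(T-t)$. Steer $(\eta_{end},-\psi_{end})$ to $0$ and reverse time. This gives a control on $[T/2,T]$ that steers $0$ to $u_{end}$. Concatenate it with a control on $[0,T/2]$ that steers $u_{in}$ to $0$. Uniqueness and time regularity of the solution follow from Proposition \ref{t:Cauchy}. For small data we use Proposition \ref{t:Local} directly, which gives \eqref{Cost}. \qed

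\appendix
\section{Function spaces and estimates}\label{s:App}

For $f=\sum\hat f(n)e^{inx}$ we set $\|f\|_{H^r}^2=2\pi\sum\langle n\rangle^{2r}|\hat f(n)|^2$, where $\langle n\rangle=(1+n^2)^{1/2}$. An operator has \emph{order} $m$ if it is bounded from $H^{r+m}$ to $H^r$ for all $r$. Fix a smooth even function $\theta_0$, equal to $1$ near $0$ and supported in $[-\f1{10},\f1{10}]$. We use the paraproduct
\[
T_af=\sum_{n,k\in\Z}\theta_0\Big(\f{n-k}{\langle n+k\rangle}\Big)\hat a(n-k)\hat f(k)e^{inx}.
\]
Then $T_1=I$ and $[\p_x,T_a]=T_{a_x}$. For real $a$, the operator $T_a$ is self-adjoint and preserves real functions.

Statements (A1)--(A5) are standard and do not depend on the choice of cutoff; see \cite[Chapter 2]{BCD} and \cite[Chapters 5 and 6]{Met}. In each of them, operator norms are bounded by the indicated norms of the coefficients.

\begin{enumerate}
\item[(A1)] $T_a$ has order $0$ if $a\in L^\infty$. It has order $\f12-\mu$ if $a\in H^\mu$ with $\mu<\f12$.
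\item[(A2)] If $\mu+r>0$, then $\|af-T_af-T_fa\|_{H^{\mu+r-1/2}}\lesssim\|a\|_{H^\mu}\|f\|_{H^r}$.
\item[(A3)] If $\mu+r>0$, $m\le\mu$ and $m<\mu+r-\f12$, then $\|(a-T_a)f\|_{H^m}\lesssim\|a\|_{H^\mu}\|f\|_{H^r}$.
\item[(A4)] If $a,b\in W^{1,\infty}$, then $T_aT_b-T_{ab}$ has order $-1$. If $p$ is a smooth symbol of order $m$, then $[T_a,p(D)]$ has order $m-1$.
\item[(A5)] On $\T$ and on $\T^2$, for $r\ge0$,
\[
\|af\|_{H^r}\lesssim\|a\|_{L^\infty}\|f\|_{H^r}+\|a\|_{H^r}\|f\|_{L^\infty}.
\]
If $\Phi(x,f)$ is smooth and $\Phi(x,0)=0$, then $\|\Phi(\cdot,f)\|_{H^r}\le C(\|f\|_{L^\infty})\|f\|_{H^r}$, also for vector-valued $f$. On $\T$, multiplication by $a\in H^\mu$ with $\mu>\f12$ is bounded on $H^r$ for $|r|\le\mu$.
\item[(A6)] (Ingham's inequality, in the form of \cite{Har}.) Let $(\mu_n)_{n\in\Z}$ be strictly increasing, with $\mu_{n+1}-\mu_n\to\infty$ as $|n|\to\infty$. For every bounded interval $J$ of positive length,
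\[
\int_J\Big|\sum_na_ne^{i\mu_nt}\Big|^2dt\simeq\sum_n|a_n|^2 .
\]
\item[(A7)] (See \cite{IKT}.) Let $\kappa$ be a $C^1$ diffeomorphism of $\T$ with $\kappa-x\in H^\mu$ and $\mu>\f32$. Then $f\mapsto f\circ\kappa$ is an isomorphism of $H^r$ for $0\le r\le\mu$.
\end{enumerate}

\end{document}
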